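\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remi}[thm]{Reminder}
\newtheorem{nota}[thm]{Notation}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\beg}{beg}
\DeclareMathOperator{\ord}{ord}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}

\begin{document}

\title[Regularity of smooth varieties of large degree]
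{Castelnuovo-Mumford regularity of smooth projective varieties of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subseteq\PP^r$ be a smooth non-degenerate complex projective variety of dimension $n$, degree $d$ and codimension at least $2$. We show that $\reg(X)\le d-1$ as soon as $d$ exceeds a number which depends only on $n$. Hence, in each dimension, the inequality $\reg(X)\le\deg(X)$ holds for all smooth projective varieties outside of a bounded family. The proof combines a product of Koszul complexes on the Galois closure of a general projection with two cohomological bounds in terms of the sectional genus, which are obtained in positive characteristic.
\end{abstract}

\maketitle

\section{Introduction}

The question behind this paper is the following one:

\begin{quote}\emph{From which degree on does the cohomology of a smooth projective variety vanish?}\end{quote}

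For arbitrary graded modules, Brodmann, Jahangiri and Linh [5] bound the regularity of the deficiency modules, and with it all of cohomology, by means of the cohomology diagonal. Bounds of such generality are necessarily very large. For a non-degenerate variety $X\subseteq\PP^r$ of dimension $n$, codimension $e$ and degree $d$, Eisenbud and Goto [8] proposed the much smaller bound $\reg(X)\le d-e+1$. For singular varieties this is false, and no polynomial in $d$ will do (McCullough-Peeva [17]). For smooth varieties it remains open.

The conjecture is true for curves [11] and for smooth complex surfaces [15]. Up to an additive constant, Kwak [13] obtains it in small dimensions from the general projection method of [15]. The conjecture of Beheshti and Eisenbud [3] on the fibres of general projections would extend this to all dimensions, again with an additive constant. The published bounds for smooth varieties of arbitrary dimension are larger by a factor. They begin with Mumford's bound $(n+1)(d-2)+2$ (s.\ [2]), which was improved in [4] and [21], and by Kwak and Park [14] to $n(d-2)+1$. In the introduction of [13], Kwak singles out the inequality $\reg(X)\le d$, for smooth varieties of any dimension, as a goal of its own. Our main result reaches this goal in large degree (s.\ Theorem 5.2):

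\begin{quote}\emph{For each $n$ there is a number $d_0(n)$ such that $\reg(X)\le d-1$ for each smooth non-degenerate complex projective variety $X$ of dimension $n$, codimension $e\ge2$ and degree $d\ge d_0(n)$.}\end{quote}

It has the following consequence (s.\ Corollary 5.3):

\begin{quote}\emph{The smooth varieties of dimension $n$ with $\reg(X)>\deg(X)$, if there are any, form a bounded family.}\end{quote}

For $e=2$ our bound is the one of Eisenbud and Goto. For $e\ge 3$ it is weaker than their conjecture, which we do not prove.

Two bounds which involve the sectional genus $g$ are established on the way. Put $\mu:=2g-2+2d$. The first one says in particular (s.\ Theorem 4.1):

\begin{quote}\emph{There is a constant $C=C(r)$ such that $H^i(X,\cO_X(k))=0$ for all $i>0$ and all $k\ge C\,d\,(\mu/d^2)^{1/r}$.}\end{quote}

The second one is useful if the genus is large (s.\ Theorem 4.5):

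\begin{quote}\emph{If $X$ is not a Roth variety, then $\reg(X)\le d-\frac{\mu}{2d}+C\,d^{1-1/r}$.}\end{quote}

Let us describe the proof of the main result. On the Galois closure of a general projection $X\to\PP^n$, the variety $X$ splits into $d$ sheets, each of which is cut out by $e$ linear forms. A product of $d$ linear ideals in a polynomial ring is $d$-regular (Conca-Herzog [6], cf.\ Derksen-Sidman [7]). We prove a substitute for this fact on the Galois closure, with an error which is concentrated along the ramification divisor (s.\ Proposition 5.1). The ramification divisors of $n+1$ general projections have no point in common. So the error can be removed, provided that certain cohomology groups of index at least $2$ vanish. If $\mu/d^2$ is small, this vanishing follows from Theorem 4.1. Otherwise Theorem 4.5 applies.

\section{Preliminaries}

We fix the notation, collect the known results to be used, and prove a lemma on the fibres of a general projection.

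\begin{nota}
(A) Unless stated otherwise, $X\subseteq P:=\PP^r_\C$ is a smooth, irreducible, non-degenerate variety of dimension $n\ge2$, codimension $e\ge2$, degree $d$ and sectional genus $g$. For a closed subscheme $Z\subseteq P$ we write $\cI_Z\subseteq\cO_P$ for its ideal sheaf. So $\reg(X)$ is the least $k$ with $H^i(P,\cI_X(k-i))=0$ for all $i>0$.

(B) Line bundles are often written additively, and pull-backs are omitted if no confusion can arise. The hyperplane class is $H$, and $E$ is the exceptional divisor of the blow-up of $P$ along $X$. Let $N$ be the normal bundle of $X$ and put
\[\cN:=N(-1),\qquad L:=\det\cN=\omega_X(n+1),\qquad \mu:=L\cdot H^{n-1}=2g-2+2d.\]

(C) Tensor products and pull-backs are taken in the derived sense, and $H^i$ of a complex means hypercohomology. A complex is \emph{built from} given complexes if it is a successive extension of them in the derived category. The symbol $\cM^\oplus$ denotes a finite direct sum of copies of $\cM$. The constants implied by $O(\cdot)$ depend only on $r$.
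\end{nota}

\begin{remi}\emph{(Positivity)}
(A) The bundle $\cN$ is the pull-back of the universal quotient bundle under the Gauss map of $X$. So $\cN$ and $L$ are globally generated.

(B) By results of Mumford, $\cI_X(d)$ and the double point class $(d-1)H-L$ are globally generated (s.\ [18], [2] and [14, Section 2]). In particular $d\le\mu\le d^2$.

(C) By Kodaira vanishing, $L$ is $0$-regular as a sheaf on $P$.

(D) We shall use Fujita's vanishing theorem [9], which holds in any characteristic: if $A$ is ample and $\cG$ is coherent on a projective scheme, then for $a\gg0$ one has $H^i(\cG\otimes A^a\otimes M)=0$ for all $i>0$ and all nef line bundles $M$.
\end{remi}

\begin{remi}\emph{(Projections and Roth varieties)}
(A) Let $\Lambda\subseteq P$ be a general linear subspace of dimension $e-1$. We choose coordinates $x_0,\dots,x_n,y_1,\dots,y_e$ with $\Lambda=V(x_0,\dots,x_n)$. The projection $f=f_\Lambda:X\to\PP^n$ is finite and flat of degree $d$. Its ramification divisor $R_\Lambda\in|L|$ is locally defined by $\det(\partial F_b/\partial y_a)$, where $F_1,\dots,F_e$ are local equations of $X$. Its discriminant has degree $\mu$. Over a general line, $f$ is a connected and simply branched cover, so its Galois group is the symmetric group $S_d$. For $n+1$ general centres, the divisors $R_\Lambda$ have empty intersection.

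(B) A point $z\in P$ is a \emph{birational centre} if the projection from $z$ maps $X$ birationally onto its image. By a theorem of Noma [20, Corollary 6.2], if $X$ contains a curve whose general point is not a birational centre, then $X$ is a \emph{Roth variety}.

This means the following (s.\ [12, Section 3] and [14, Sections 2, 3]). Consider the scroll $\PP(\cO^2\oplus\cO(a_1)\oplus\dots\oplus\cO(a_{n-1}))$ over $\PP^1$, with all $a_i\ge1$ and with fibre class $\Pi$, and put $c:=\sum a_i$. Then $X$ is a smooth member of $|bH+\Pi|$ for some $b\geq 1$, embedded by a subsystem of the tautological system $|H|$. It contains the vertex line $\ell$, and
\[c\ge e,\qquad d=bc+1,\qquad L=bH+(c-1)\Pi,\qquad \Pi\cdot\ell=\Pi\cdot H^{n-1}=b.\]
On $X$, the base locus of $H-\Pi$ is contained in $\ell$.
\end{remi}

\begin{remi}\emph{(Reduction modulo $p$)}
The variety $X$, together with finitely many line bundles and sections, is defined over a finitely generated subring of $\C$. After localizing this ring, the geometric closed fibres are smooth and irreducible and satisfy Reminder 2.2(A)--(C). We may also assume that they inherit the ampleness of given line bundles and given bounds on the dimension of base loci. We call such a fibre a \emph{reduction} of $X$. By semicontinuity, if a cohomology group of a perfect complex vanishes on a reduction, then it vanishes over $\C$.
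\end{remi}

From now on we put $m:=(n+1)^n$. In the proof of the next lemma, the use of a subspace which is stable under multiplication is adapted from the proof of the main theorem of [3].

\begin{lem}
For very general $\Lambda$, each fibre of $f_\Lambda$ has length at most $m$ at each of its points.
\end{lem}

\begin{proof}
By symmetry it suffices to treat the points with $x_0\neq0$. We fix $x_0$ and let $X^\circ\subseteq\C^r$ be the corresponding affine part of $X$. There the projection is given by a very general matrix $A\in\C^{n\times r}$. We claim that
\[\ord(A\gamma-A\gamma(0))\le(n+1)\ord(\gamma-\gamma(0))\]
for each non-constant arc $\gamma\in X^\circ(\C[[t]])$. This will prove the lemma. Indeed, the integral closure of the ideal of the fibre at a point then contains the $(n+1)$-st power of the maximal ideal. As the ideal of the fibre is generated by a regular sequence, its colength equals its multiplicity, and so it is at most $m$.

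Assume that the claim fails. Then there is some $\nu\ge1$ with the following property, where $M:=(n+1)\nu+1$. The variety of all triples $(A,c,\gamma)$ with $c\in\C^n$ and
\[\gamma\in X^\circ(\C[t]/t^M),\qquad \ord(\gamma-\gamma(0))=\nu,\qquad A\gamma\equiv c \bmod t^M\]
dominates the space of matrices. By generic smoothness it has a point at which each tangent vector $\dot A$ can be lifted. So for each $\dot A\in\C^{n\times r}$ there are $\dot c\in\C^n$ and a section $\dot\gamma$ of $\gamma^*T_X$ with
\begin{equation}\label{jet}
\dot A\gamma+A\dot\gamma\equiv\dot c\mod t^M .
\end{equation}
We extend $\gamma$ to an arc. Its derivative has order $\nu-1$, and $A\gamma'\equiv0\bmod t^{M-1}$. So the square matrix $A|_{\gamma^*T_X}$ has an elementary divisor of order at least $M-\nu=n\nu+1$. Hence there is a row vector $h=(h_1,\dots,h_n)$ over $\C[[t]]$ with $h(0)\ne0$ and $hA|_{\gamma^*T_X}\equiv0\bmod t^{n\nu+1}$.

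Now multiply \eqref{jet} by $h$. It follows that the $\C$-span $U$ of $h_1,\dots,h_n$ in $\C[t]/t^{n\nu+1}$ is stable under multiplication by the coordinates of $\gamma$. Some coordinate of $\gamma-\gamma(0)$ has order $\nu$. It acts nilpotently on $U$, so its $n$-th power annihilates $U$. As $U$ contains a unit, this is a contradiction.
\end{proof}

\section{A Vanishing Criterion in Positive Characteristic}

In this section $X\subseteq P$ is a reduction, over an algebraically closed field of characteristic $p$. The letters $q$ and $q_0$ denote powers of $p$. By $\cM^{[q]}$ we denote the pull-back of a complex $\cM$ under the $q$-th power map. Likewise $\Sigma^{[q]}$ is the preimage of a subscheme $\Sigma$.

Our aim is a criterion which allows us to bound cohomology by looking at one subvariety of $P$ at a time. Measuring positivity through Frobenius pull-backs is an idea which we take from Arapura [1] (cf.\ also [22]).

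\begin{defin}
A \emph{model} of a subvariety $W\subseteq P$ is a birational morphism $h:W'\to W$ from a projective variety $W'$. Let $t,\delta\ge0$. A perfect complex $\cM$ on $W'$ is \emph{of type} $(t,\delta)$ if there are $q_0$, an integer $0\le l\le\delta q_0$ and a section $0\ne\psi\in H^0(W',\cO(l))$ with the following property. For each ample line bundle $A$ on $W'$, all $a\gg0$ and all $q\gg0$ (depending on $A$ and $a$), multiplication by $\psi^{q/q_0}$ annihilates
\[H^i(W',\cM^{[q]}\otimes A^a(\nu))\qquad\text{for all } i>0 \text{ and all }\nu\ge tq .\]
For $\delta=0$ this means that these groups vanish.
\end{defin}

\begin{rem}
(A) Let $\cM$ be of type $(t,\delta)$. Then so are $\cM^\oplus$ and $\cM[1]$, and $\cM(-b)$ is of type $(t+b,\delta)$ for $b\geq0$. An extension of two complexes of types $(t,\delta)$ and $(t,\delta')$ is of type $(t,\delta+\delta')$. To see this, pass to a common $q_0$ and multiply the two sections.

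(B) Let $0\ne\psi\in H^0(\cO(l))$. Assume that $\psi:\cM^{[q_0]}\to\cM^{[q_0]}(l)$ factors through $\cM_0^{[q_0]}(l')$, where $l'\ge0$ and $\cM_0$ is of type $(t,\delta)$. Pulling back this factorization under Frobenius, we see that $\cM$ is of type $(t,\delta+l/q_0)$. We express this situation by saying that \emph{on $\cM$, the section $\psi$ factors through $\cM_0$}.

(C) The following complexes are of type $(t,0)$:
\begin{enumerate}
\item[(i)] a line bundle $M$ such that $M+tH$ is nef;
\item[(ii)] a vector bundle $\cM$ such that $\cM(t)$ is nef, if $W'$ is a smooth curve;
\item[(iii)] a perfect complex whose cohomology sheaves lie in degrees $\le-\dim W'$;
\item[(iv)] $h^*\cG$, if $\cG$ is a $0$-regular sheaf on $P$ and $t\ge r+2$;
\item[(v)] $\varphi^*\cO(-j)[1]$, if $\varphi:W'\to\PP^1$ is a morphism and $j\ge0$.
\end{enumerate}
Here (i) is Fujita's theorem, (ii) follows from Serre duality, and (iii) is clear. For (iv), use a resolution of $\cG$ by the bundles $\cO(-j)^\oplus$ with $0\le j\le r+1$ and apply (i). In (v) we may assume that $\varphi$ is not constant. Let $D$ be one of its fibres. For $a\gg0$ and all $\nu\ge0$, the bundle $A^a(\nu)$ has no higher cohomology on $W'$ and on $D$. The sequences $0\to\cO(-(j+1)D)\to\cO(-jD)\to\cO_D\to0$ now show that $H^i(A^a(\nu)\otimes\cO(-jD))=0$ for all $i\ge2$ and all $j\ge0$.
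\end{rem}

\begin{prop}
Let $\cC$ be a perfect complex on $P$ with cohomology sheaves in degrees $\le0$. Assume that each subvariety $W\subseteq P$ of positive dimension has a model $h$ such that $h^*\cC$ is of type $(t,\delta)$. Then
\[H^i(P,\cC(k))=0\qquad\text{for all } i>0\text{ and all }k\ge t+r(\delta+1).\]
\end{prop}

\begin{proof}
Put $t_w:=t+w(\delta+1)$. By induction on $w$ we show that each coherent sheaf $\cG$ on $P$ with support of dimension at most $w$ satisfies
\begin{equation}\label{dev}
H^i(\cC^{[q]}\otimes\cG(\nu))=0\qquad\text{for } i>0,\ q\gg0\text{ and }\nu\ge t_wq .
\end{equation}
The case $w=0$ is clear. For $w>0$ we may filter $\cG$ and so assume that it is an $\cO_W$-module for a variety $W$ of dimension $w$.

Take $h$, $\psi$, $q_0$ and $l$ as in Definition 3.1, and let $A$ be ample on $W'$. Let $D\subset W'$ be the divisor of $\psi$. Choose $a$ so large that, in addition, $A^a$ and $A^a|_D$ have no higher direct images under $h$. Consider the exact sequence
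\[0\to A^a(\nu-lq/q_0)\xrightarrow{\psi^{q/q_0}}A^a(\nu)\to A^a(\nu)|_{(q/q_0)D}\to0,\]
where $\nu\ge(t_{w-1}+\delta)q$ and $q\gg0$, and tensor it with $h^*\cC^{[q]}$. The first map induces zero on higher cohomology. The last term is filtered by the sheaves $A^a|_D(\nu-jl)$ with $0\le j<q/q_0$. As $h_*(A^a|_D)$ has support of dimension $<w$, it contributes no higher cohomology by induction. So $\cG_0:=h_*A^a$ has the vanishing property \eqref{dev} for all $\nu\ge(t_{w-1}+\delta)q$.

The sheaf $\cG_0$ is torsion-free of rank one on $W$. Hence, for some $b$, there is an injection $\cG_0(-b)^\oplus\to\cG$ whose cokernel has support of dimension $<w$. This gives \eqref{dev} for $\cG$.

Finally take $\cG=\cO_P$ and $\nu=kq$. As $P$ is Frobenius split, $H^i(\cC(k))$ injects into $H^i(\cC^{[q]}(kq))$.
\end{proof}

The sections $\psi$ will be required to vanish on loci of codimension two. The next lemma shows that these loci are small. For a class $\alpha$ of codimension two on a model $W'$ of dimension $w\geq2$, we write $\alpha\preceq\beta$ if
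\[\alpha\cdot\Theta_1\cdots\Theta_{w-2}\le\beta\,H^2\cdot\Theta_1\cdots\Theta_{w-2}\]
for all globally generated line bundles $\Theta_i$ on $W'$.

\begin{lem}
Let $W'$ be a model of a subvariety $W\subseteq P$ of dimension at least $2$.
\begin{enumerate}
\item[(a)] If $W\not\subseteq X$ and $\cI_X\cO_{W'}=\cO(-F)$ is invertible, then
\[F\cdot(L+H-F)\preceq O(d)\quad\text{and}\quad F\cdot L\preceq O(\mu).\]
\item[(b)] If $W\subseteq X$, then $c_2(\cN)\preceq O(d)$ and $L^2\preceq O(\mu)$.
\end{enumerate}
\end{lem}

\begin{proof}
We cut with general members of the systems $|\Theta_i|$ and pass to a component. So it suffices to prove the inequalities on an integral projective surface $Z\to P$, which in case (a) is not mapped into $X$.

Let $\Delta\subseteq X\times Z$ be the preimage of the diagonal of $P\times P$. It is regularly embedded. In case (a) we have $\Delta\cong F$, with Segre class $s(\Delta)=c(T_X)^{-1}(1+F)^{-1}\cap[F]$. In case (b) we have $\Delta\cong Z$ and $s(\Delta)=c(T_X)^{-1}\cap[Z]$.

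Let $H_1$ and $H_2$ be the hyperplane classes of the two factors. The ideal of $\Delta$ is generated by sections of $H_1+H_2$. So, on the blow-up of $\Delta$, the difference $\xi$ of $H_1+H_2$ and the exceptional divisor is nef. By the definition of Segre classes, the inequalities $\xi^{n+2}\ge0$ and $L\cdot\xi^{n+1}\ge0$ read as follows (cf.\ [10, Proposition 4.4]):
\[\int(1+2H)^{n+2}s(\Delta)\le\binom{n+2}2d\,H^2,\qquad \int L\,(1+2H)^{n+1}s(\Delta)\le\binom{n+1}2\mu\,H^2 .\]
In case (a) the left hand sides are $F\cdot(L+(n+3)H-F)$ and $F\cdot L$, and $F\cdot H\geq 0$. In case (b) the second one is $L\cdot(L+(n+1)H)$. As $c(T_X)^{-1}=c(N)(1+H)^{-r-1}$, the first one is $c_2(\cN)+O(L\cdot H+H^2)$. Moreover $0\le L\cdot H\le dH^2$ by Reminder 2.2(B).
\end{proof}

For $d\le\beta\le d^2$ we put
\[\delta(\beta):=d\,(\beta/d^2)^{1/r}.\]
Then $\delta(\beta)^w\ge\beta d^{w-2}$ for $2\le w\le r$. So for each constant $K=O(1)$ there is an integer $\delta=O(\delta(\beta))$ such that
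\begin{equation}\label{num}
\delta^w>K\beta(\delta+d)^{w-2}\qquad\text{for }2\le w\le r .
\end{equation}

\begin{lem}
Let $W'$ be a model of dimension $w\ge1$ and let $F\subseteq W'$ be an effective Cartier divisor such that $\Theta:=dH-F$ is globally generated. Let $\Sigma\subseteq F$ be the zero scheme of a regular section of a globally generated line bundle $Q$ on $F$. Let $d\le\beta\le d^2$ and, if $w\ge2$, assume that $[\Sigma]\preceq O(\beta)$. Then, for some $q$ and some integer $\delta=O(\delta(\beta))$, a non-zero section of $\cO_{W'}(\delta q)$ vanishes on $\Sigma^{[q]}$.
\end{lem}

\begin{proof}
If $w=1$, then $\Sigma$ is empty. Let $w\ge2$. The structure sheaf of $\Sigma^{[q]}$ is filtered by the $q^2$ line bundles $\cO_\Sigma(-iF-jQ)$ with $0\le i,j<q$. Each of them embeds into $\cO_\Sigma(q\Theta)$, as the difference $(q-i)\Theta+idH+jQ$ is globally generated. So
\[h^0(\Sigma^{[q]},\cO(\delta q))\le\frac{q^w}{(w-2)!}\,[\Sigma]\cdot(\delta H+\Theta)^{w-2}+o(q^w).\]
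As $H$ and $\Theta$ are nef and $dH-\Theta$ is effective, we have
\[[\Sigma]\cdot(\delta H+\Theta)^{w-2}\le O(\beta)(\delta+d)^{w-2}H^w.\]
On the other hand $h^0(W',\cO(\delta q))=q^w\delta^wH^w/w!+o(q^w)$. We conclude by \eqref{num}.
\end{proof}

\section{Bounding Cohomology in Terms of the Sectional Genus}

Now $X$ is again a complex variety. Our first bound concerns cohomology of index at least $2$.

\begin{thm}
Let $u\geq1$. Let each of $Z_1,\dots,Z_u$ be either $X$ or a divisor on $X$ which belongs to $|L|$, and put $\cA:=\cI_{Z_1}\otimes\dots\otimes\cI_{Z_u}$. There is a constant $C=C(r,u)$ such that
\[H^i(P,\cA(k))=0\qquad\text{for all } i\ge2\text{ and all }k\ge C\,d\,(\mu/d^2)^{1/r}.\]
\end{thm}

\begin{proof}
In this proof the constants may also depend on $u$. We pass to a reduction. By Proposition 3.3 it suffices to show that each subvariety $W$ of positive dimension has a model on which $\cA[1]$ is of type $(O(1),O(\delta(\mu)))$.

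Call a complex on $X$ \emph{elementary} if it is built from $O(1)$ complexes of the following two kinds:
\begin{itemize}
\item $L^{-a}(-b)^\oplus[j]$, with $j\ge0$ and $0\le a,b\le O(1)$;
\item $\mathcal V[j]$, with $j\ge r$ and $\mathcal V$ a vector bundle.
\end{itemize}
A tensor product of $O(1)$ exterior powers of $\cN^*$ is elementary. Indeed, it is the pull-back of one of finitely many bundles on the Grassmannian, and each of these has a resolution over $\mathbb Z$ by sums of negative line bundles, which we cut off after $r$ steps.

Let $\iota:X\to P$ be the inclusion. The complex $\iota^*\cI_X$ is built from the $\bigwedge^jN^*[j-1]$ with $j\ge1$. If $Z\in|L|$, then $\cI_Z/\cI_X=\iota_*L^{-1}$, and $\iota^*\iota_*L^{-1}$ is built from the $\bigwedge^jN^*\otimes L^{-1}[j]$ with $j\ge0$. As $L^{-1}=\bigwedge^e\cN^*$, it follows that $\iota^*\cA$ is elementary. The cone of $\cA\to\cO_P$ is built from the complexes $\cI_{Z_1}\otimes\dots\otimes\cI_{Z_{j-1}}\otimes\cO_{Z_j}$. By the projection formula, each of them is the direct image of an elementary complex.

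\emph{First let $W\subseteq X$.} It suffices to treat $L^{-a}[1]$. Let $\Sigma\subseteq W$ be the common zero scheme of two general sections of $L$. By Lemmas 3.4(b) and 3.5 there is a section $\psi\ne0$ of degree $O(\delta(\mu))q_0$ which vanishes on $\Sigma^{[q_0]}$. Let $W'$ be the blow-up of $\Sigma$, with exceptional divisor $G$. Then $L=G+\varphi^*\cO(1)$ for a morphism $\varphi:W'\to\PP^1$, and $\psi$ vanishes on $q_0G$. So on $L^{-a}[1]$ the section $\psi^a$ factors through $\varphi^*\cO(-a)[1]$. We conclude by Remark 3.2(B) and (C)(v).

\emph{Now let $W\not\subseteq X$.} Let $h:W'\to W$ be the blow-up of $X\cap W$, with exceptional divisor $F$. As $\cA[1]$ is built from $\cO_P[1]$ and the cone of $\cA\to\cO_P$, it suffices to treat $h^*\iota_*L^{-a}$.

Let $\sigma\in H^0(X,L)$ be general, with divisor $R$, so that $\sigma$ is regular on $F$. Put $\Sigma:=h^{-1}(R)$. By Lemmas 3.4(a) and 3.5 there is a section $\psi\ne0$ of degree $O(\delta(\mu))q_0$ which vanishes on $\Sigma^{[q_0]}$. Let $\cG$ be the cokernel of $\sigma^{a+1}:\iota_*L^{-a}\to\iota_*L$. It is annihilated by $\cI_R^{a+1}$ and has projective dimension $e+1$. So $(h^*\cG)^{[q_0]}$ has at most $e+2$ non-zero cohomology sheaves, and they are annihilated by $\psi^{a+1}$. Therefore $\psi^{(a+1)(e+2)}$ acts as zero on this complex in the derived category.

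By the triangle $\cG[-1]\to\iota_*L^{-a}\to\iota_*L$, it follows that on $h^*\iota_*L^{-a}$ this power of $\psi$ factors through $h^*\iota_*L$. We conclude by Reminder 2.2(C) and Remark 3.2(B), (C)(iv).
\end{proof}

To include the first cohomology we need hypotheses of nefness. In the next result the line bundle $\Phi$ is only needed for Roth varieties; in all other cases we shall take $\Phi=0$ and $c=0$.

\begin{prop}
Let $\lambda,c\ge0$ be integers and let $\Phi$ be a line bundle on $X$. Assume that $\lambda H-E$ and $\lambda H-L+\Phi$ are nef, and that the base loci of $\Phi$ and of $cH-\Phi$ have dimension at most $1$. Then
\[\reg(X)\le\lambda+O(c+d^{1-1/r}).\]
\end{prop}

\begin{proof}
If we replace $\lambda$ by $\lambda+1$, the two nef classes become ample. So we may pass to a reduction. Observe that $\delta(d)=d^{1-1/r}$. By Proposition 3.3 it suffices to find, for each subvariety $W$ of dimension $w\ge1$, a model $h$ such that $h^*\cI_X$ is of type $(\lambda+e,O(c+\delta(d)))$.

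\emph{First let $W\not\subseteq X$.} Let $W'$ be the blow-up of $X\cap W$, with exceptional divisor $F$. Then $\lambda H-F$ is nef, so $\cO(-F)$ and $\cO_F$ are of type $(\lambda,0)$. Put
\[\cE:=\ker(N^*|_F\to\cO_F(-F)).\]
This is a bundle of rank $e-1$ on $F$. Locally, the Koszul complex of $X$ pulls back to the Koszul complex of a sequence $(f,0,\dots,0)$, where $f$ is an equation of $F$. So the cohomology sheaves of $h^*\cO_X$ are the $\bigwedge^j\cE$, in degree $-j$. Hence $h^*\cI_X$ is built from $\cO(-F)$ and the complexes $\bigwedge^j\cE[j-1]$ with $1\le j<e$.

The dual of $\cE(1)$ is a quotient of $\cN|_F$, and its determinant is $Q:=(L+H-F)|_F$. So $e-1$ general sections define a map $\cE(1)\to\cO_F^{e-1}$ whose determinant is a regular section $\sigma$ of $Q$. By Cramer's rule, multiplication by $\sigma$ factors as
\[\textstyle\bigwedge^j\cE\to\cO_F(-j)^\oplus\to\bigwedge^j\cE\otimes Q .\]
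By Lemmas 3.4(a) and 3.5 there is a section $\psi\ne0$ of degree $O(\delta(d))q_0$ whose restriction to $q_0F$ is divisible by the Frobenius pull-back of $\sigma$. So on $\bigwedge^j\cE$ the section $\psi$ factors through $\cO_F(-j)^\oplus$, and we are done in this case.

\emph{Now let $W\subseteq X$.} Then $h^*\cI_X$ is built from the $\bigwedge^j\cN^*(-j)[j-1]$ with $1\le j\le e$. The bundle $N^*(\lambda)$ is nef, as $\lambda H-E$ is nef on $E$. So, if $w=1$, we take the normalization of $W$ and apply Remark 3.2(C)(ii), (iii).

Let $w\ge2$. Consider the bundle $\PP(\cN|_W)$ of quotients of rank one, with its tautological quotient $M$. Take $e-1$ general sections of $\cN$. Their common zero scheme, as sections of $M$, has pure dimension $w$. On it, linear dependence of the sections in $\cN$ is one further condition, so it occurs only in dimension $<w$. Hence the reduced zero scheme is a model $W'$ of $W$, and its class is $M^{e-1}$. On $W'$ we get an exact sequence and an injection
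\[0\to\cO(-M)\to\cN^*\to\cK\to0,\qquad\cK\to\cO^{e-1}.\]
The determinant of the injection defines a divisor $G\in|L-M|$.

We claim that $\delta H-G$ is big for some $\delta=O(\delta(d))$. As $M$ and $L$ are globally generated, $\cO_G(-iG)$ embeds into $\cO_G(qM)$ for $0\le i<q$. Counting sections as in Lemma 3.5 (cf.\ Siu's criterion [16, Theorem 2.2.15]), we see that it suffices to have
\[\delta^wH^w>w\,G\cdot(\delta H+M)^{w-1}.\]
We index the Schur classes of $\cN$ so that $c_i=s_{(1^i)}$. The direct image of $G\cdot M^j$ on $W$ is $c_1s_{(j)}-s_{(j+1)}$. This is $0$ for $j=0$, and it is $s_{(j,1)}$ for $j\ge1$. By Pieri's rule, $c_2c_1^{j-1}-s_{(j,1)}$ is a sum of Schur classes, and these are non-negative because $\cN$ is globally generated (s.\ [10, Example 12.1.7]). So Lemma 3.4(b) and Reminder 2.2(B) give
\[G\cdot M^j\cdot H^{w-1-j}\le c_2(\cN)\cdot L^{j-1}\cdot H^{w-1-j}\le O(d^j)H^w\qquad(j\ge1).\]
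Thus $G\cdot(\delta H+M)^{w-1}\le O(d)(\delta+d)^{w-2}H^w$, and the claim follows from \eqref{num}.

Choose a section $\psi\ne0$ of degree $\delta q_0$ which vanishes on $q_0G$. The bundle $\bigwedge^j\cN^*$ is built from $\bigwedge^j\cK$ and $(\bigwedge^{j-1}\cK)(G-L)$. For all $i$ we have
\[\textstyle\bigwedge^i\cK\subseteq\bigwedge^i\cO^{e-1}\subseteq(\bigwedge^i\cK)(G).\]
So $\psi$ factors through $\cO^\oplus$ on the first of these two bundles, and through $\cO(-L)^\oplus$ on the second. Finally, as $w\ge2$, both $\Phi$ and $cH-\Phi$ have sections which do not vanish identically on $W$. On $\cO(-L)$ their product factors through $\cO(\Phi-L)$. Hence $\cO(-L)$ is of type $(\lambda,c)$, and Remark 3.2 completes the proof.
\end{proof}

Next we show that $\lambda$ may be chosen well below $d$ if the genus is large. The first step belongs to the theory of non-birational centres (cf.\ [19], [21]); we include the short argument.

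\begin{lem}
Let $C\not\subseteq X$ be an integral curve which meets $X$. Then a general point of $C$ is a birational centre.
\end{lem}

\begin{proof}
Assume the contrary. For a general pair $(z,x)\in C\times X$, the line through $z$ and $x$ contains another point $x'$ of $X$. Locally $x'$ depends holomorphically on $(z,x)$, and $x\mapsto x'$ is a local isomorphism for fixed $z$. On the affine cones we write $x'=x+tz$ with $t\ne0$, and we let $T_x$ be the tangent space of the cone over $X$.

Differentiating with respect to $x$ gives $T_{x'}\subseteq T_x+\C z$. Differentiating along $C$ then gives $\dot z\in T_x+\C z$. So, for general $x$, the cone over $C$ lies in a space which contains $T_x$ in codimension at most one.

Let $\ell$ be the line which joins a point $z_0\in C\cap X$ to a point of $C\setminus X$. By the above, $\ell$ meets the general tangent space of $X$. So the projection from $\ell$ maps $X$ onto a variety of dimension $<n$. But $X\cap\ell$ is a finite local complete intersection in $X$. Hence its blow-up has a fibre $\PP^{n-1}$ over $z_0$, which the projection embeds linearly. The image of $X$ must be this linear space, in contradiction to $e\ge2$.
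\end{proof}

The following estimate is a variant of the Castelnuovo-Severi inequality.

\begin{lem}
Let $C\subseteq P$ be an integral curve whose general point is a birational centre. Put $\tau:=L\cdot C$ if $C\subseteq X$. Otherwise let $\tau$ be the degree of $E$ on the strict transform of $C$. Then
\[\frac{\tau}{\deg C}\le d-\frac{\mu}{2d}+O(1).\]
\end{lem}

\begin{proof}
Let $\Lambda$ be very general. Then $\Lambda\cap C=\emptyset$. For general $z\in C$, the span of $\Lambda$ and $z$ meets $X$ in $d$ distinct points, and no two of those different from $z$ are collinear with $z$.

Choose a smooth projective curve $\Gamma$ with a finite map $z:\Gamma\to C$ and $d$ distinct maps $s_i:\Gamma\to X$ such that $f\circ s_i$ is the projection of $z$ from $\Lambda$. We normalize degrees on $\Gamma$ so that $\deg H=1$. Put
\[v_i:=y(z)-y(s_i)\in H^0(\Gamma,\cO(1))^e.\]
Let $J$ be the set of all $i$ with $v_i\ne0$. It has $d'=d-1$ elements if $C\subseteq X$, and $d'=d$ elements otherwise. For $i\in J$ let $E_i$ be the divisor of common zeros of the components of $v_i$, and let $D_{ij}$ be the corresponding divisor for $v_i-v_j$. Put $\theta:=\sum_{i\in J}\deg E_i\le d$.

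Let $\eta$ be a linear combination of $y_1,\dots,y_e$, which is general with respect to a given point of $\Gamma$. Let $\chi$ be the characteristic polynomial of $\eta$ for the cover $f$. The form $\chi(\eta)$ vanishes on $X$. The derivative $\chi'(\eta)$ is divisible on $X$ by the different, whose divisor is $R_\Lambda\in|L|$. The discriminant of $\chi$ is divisible by the discriminant of $f$. We compare orders of vanishing at each point of $\Gamma$ and obtain
\[\frac\tau{\deg C}\le\theta\qquad\text{and}\qquad\sum_{i\ne j}\deg D_{ij}\ge\mu .\]
The last sum runs over ordered pairs, and the pairs which are not contained in $J$ contribute at most $2d$.

Let $i\ne j$ belong to $J$. Then $v_i\wedge v_j=v_i\wedge(v_j-v_i)=(v_i-v_j)\wedge v_j$ is a non-zero vector of sections of $\cO(2)$, and it vanishes on $D_{ij}+\max(E_i,E_j)$. So
\[\deg E_i+\deg E_j+\deg D_{ij}\le2+\deg\min(E_i,E_j).\]
By Lemma 2.5, each point of $\Gamma$ lies on at most $m$ of the divisors $E_i$. Summing over all ordered pairs in $J$, we therefore get
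\[2(d'-1)\theta+\mu-2d\le2d'(d'-1)+md .\]
This proves the lemma.
\end{proof}

\begin{thm}
Let $c$ be as in Reminder 2.3(B) if $X$ is a Roth variety, and put $c:=0$ otherwise. Then
\[\reg(X)\le d-\frac{\mu}{2d}+O(c+d^{1-1/r}).\]
\end{thm}

\begin{proof}
We verify the hypotheses of Proposition 4.2 for a suitable integer $\lambda=d-\frac\mu{2d}+c+O(1)$. By Lemmas 4.3 and 4.4, the class $\lambda H-E$ is non-negative on all curves which do not lie in $E$. So it is nef provided that $N^*(\lambda)$ is nef on each curve $C\subseteq X$. As $N^*\otimes L(1)=\bigwedge^{e-1}\cN$ is globally generated, this holds for $C$ if $L\cdot C\le(\lambda-1)\deg C$.

If $X$ is not a Roth variety, the last inequality holds for all $C\subseteq X$ by Reminder 2.3(B) and Lemma 4.4. So we may take $\Phi=0$.

Let $X$ be a Roth variety. Then $\mu=bd+(c-1)b<(b+1)d$ and $2b<d$, so we may assume that
\[\lambda\ge d-b+c\ge b+c.\]
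For a curve $C\ne\ell$ in $X$ we have $\Pi\cdot C\le\deg C$, and hence $L\cdot C\le(\lambda-1)\deg C$.

Now consider $\ell$. At a general point of $\ell$, the tangent space of $X$ is spanned by $\ell$ and the tangent space of the fibre of $X\to\PP^1$. So it is the image of the corresponding fibre of the scroll. Hence $\cN|_\ell$ is the pull-back of a globally generated bundle on $\PP^1$ under a map of degree $b$. This bundle has no trivial summand, since such a summand would give a hyperplane containing all fibres of the scroll. So each of the $e\ge2$ summands of $\cN|_\ell$ has degree at least $b$. As $L\cdot\ell=d-1$, each has degree at most $d-1-b$. Thus $N^*(\lambda)|_\ell$ is nef.

Finally put $\Phi:=(c-1)\Pi$. Then $\lambda H-L+\Phi=(\lambda-b)H$ is nef, $\Phi$ is globally generated, and the base locus of $cH-\Phi$ lies in $\ell$.
\end{proof}

\section{Bounding $\reg(X)$ in Terms of the Degree}

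The bounds of the previous section contain error terms. The next result has none, but it only concerns classes which come from a smaller ideal. We put $u:=e(m-1)$.

\begin{prop}
Let $d\ge r$, let $\Lambda$ be very general and let $R:=R_\Lambda$. Then the map
\[H^1(P,(\cI_R^u\cdot\cI_X)(d-2))\to H^1(P,\cI_X(d-2))\]
induced by the inclusion is zero.
\end{prop}

\begin{proof}
We use the coordinates of Reminder 2.3(A). Let $\mathbb F$ be the Galois closure of $\C(X)$ over $\C(\PP^n)$. Let $\pi:Y\to P$ be a generically finite morphism from a smooth projective variety with function field $\mathbb F(y_1/x_0,\dots,y_e/x_0)$.

Let $y^{(i)}=(y^{(i)}_1,\dots,y^{(i)}_e)$, for $i=1,\dots,d$, be the conjugates of $y|_X$. Their components are homogeneous of degree one and integral over $\C[x_0,\dots,x_n]$. So they are sections of $\cO_Y(1):=\pi^*\cO_P(1)$, and they vanish over $\Lambda$. Put
\[v_{ia}:=y_a-y^{(i)}_a\in H^0(Y,\cO_Y(1)).\]
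After blowing up $Y$, we may assume that $v_{i1},\dots,v_{ie}$ generate an invertible ideal $\cO(-E_i)$ for each $i$. Let
\[K_i:=\Big[\textstyle\bigwedge^e\cO_Y(-1)^e\to\dots\to\bigwedge^2\cO_Y(-1)^e\to\cO_Y(-1)^e\Big]\]
be the Koszul complex of these sections without its last term, placed in degrees $\le0$. It has an augmentation $K_i\to\cO_Y$. Put $K:=K_1\otimes\dots\otimes K_d$. In degree $-j$ this complex is a sum of copies of $\cO_Y(-d-j)$.

Let $\omega:=\cO_Y(K_{Y/P})=\omega_Y(r+1)$. We shall show that $H^1(Y,\omega\otimes K(d-2))=0$, and that the inclusion $\cI_R^u\cI_X\to\cI_X$ factors through $R\pi_*(\omega\otimes K)$.

\smallskip
\emph{Step 1: The $de$ sections $v_{ia}$ are linearly independent over $\C$.}

Consider a relation $\sum c_{ia}v_{ia}=0$. As the $y_a/x_0$ are algebraically independent over $\mathbb F$, we have $\sum_ic_{ia}=0$ for all $a$, and $\sum c_{ia}y_a^{(i)}=0$. So the relations form an $S_d$-submodule of $V\otimes\C^e$, where $V$ is the standard representation. As $V$ is irreducible, this submodule has the form $V\otimes U$.

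If $U\ne0$, some non-zero linear combination of the $y_a|_X$ is equal to all its conjugates. Being integral over $\C[x_0,\dots,x_n]$, it is then a linear form in $x_0,\dots,x_n$. This is impossible, because $X$ is non-degenerate.

\smallskip
\emph{Step 2: $H^1(Y,\omega\otimes K(d-2))=0$.}

In degree $-j$, the complex $\omega\otimes K(d-2)$ is a sum of copies of $\omega_Y(r-1-j)$. This term contributes to $H^1$ through its cohomology of index $j+1$. For $j\le r-2$ this cohomology vanishes by the Kawamata-Viehweg theorem, and for $j\geq r$ it vanishes by dimension. So it suffices to show that the differential from degree $-r$ to degree $1-r$ is surjective on $H^r$.

By Serre duality, this means that the map
\[\tau\mapsto\sum_{i,a}v_{ia}\cdot\varepsilon_{ia}(\tau)\]
is injective on the vector space
\[\bigoplus_{\substack{j_1+\dots+j_d=r-1\\ j_i\ge0}}\ \bigotimes_{i=1}^d\ \textstyle\bigwedge^{1+j_i}\C^e.\]
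Here $\varepsilon_{ia}$ is, up to sign, exterior multiplication by the $a$-th basis vector in the $i$-th factor. By Step 1, an element $\tau$ of the kernel is annihilated by all the $\varepsilon_{ia}$. So each of its non-zero components has $j_i=e-1$ for all $i$. As $d(e-1)>r-1$, we get $\tau=0$.

\smallskip
\emph{Step 3: The trace induces a morphism $R\pi_*(\omega\otimes K)\to\cI_X$.}

By the Grauert-Riemenschneider theorem, $\omega$ has no higher direct images. So $R\pi_*(\omega\otimes K)$ is computed term by term. The augmentation and the trace $\pi_*\omega\to\cO_P$ define a map from this complex to $\cO_P$. Its image is generated by traces of elements of
\[\pi_*\omega\cdot v_{1a_1}\cdots v_{da_d}.\]
As $X$ is reduced, it suffices to check at the generic point of $X$ that these traces lie in $\cI_X$.

Let $B$ be the local ring of $P$ at this point, and let $B'$ be its integral closure in $\C(Y)$. As $X$ dominates $\PP^n$, the ring $B'$ is \'etale over $B$, and it is the stalk of $\pi_*\omega$. Moreover
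\[B'/\cI_XB'=\mathbb F\otimes_{\C(\PP^n)}\C(X)=\mathbb F^d,\]
and $v_{i1},\dots,v_{ie}$ vanish in the $i$-th factor. So the products $v_{1a_1}\cdots v_{da_d}$ lie in $\cI_XB'$, and the traces lie in $\cI_X$.

\smallskip
\emph{Step 4: The inclusion $\cO_Y(-e\sum E_i)\to\cO_Y$ factors through $K$ in the derived category.}

This is the usual Skoda complex (cf.\ [16, Section 9.6]). The sheaves
\[\textstyle(\bigwedge^j\cO_Y(-1)^e)\otimes\cO((j-e)E_i),\qquad 0\le j\le e,\]
form a subcomplex of the Koszul complex of $v_{i1},\dots,v_{ie}$. It is exact, because it is a twist of the Koszul complex of the surjection $\cO_Y(-1)^e\otimes\cO(E_i)\to\cO_Y$. So its terms with $j\ge1$ form a subcomplex of $K_i$ which resolves $\cO(-eE_i)$. Now take the tensor product over all $i$.

\smallskip
\emph{Step 5: $\cI_R^u\cI_X\subseteq\pi_*(\omega(-e\sum E_i))$.}

Let $\nu$ be the valuation of a prime divisor on $Y$, with valuation ring $B$ and uniformizer $t$. Let $\nu_i$ be the coefficient of this divisor in $E_i$, numbered so that $\nu_1\ge\nu_2\ge\cdots$. We must show that
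\begin{equation}\label{val}
u\,\nu(\cI_R)+\nu(\cI_X)+\nu(K_{Y/P})\ge e\sum_i\nu_i .
\end{equation}
As $K_{Y/P}$ is effective, we may assume that $\nu_1>0$. Then the centre of $\nu$ on $P$ does not lie in $\Lambda$, so we may dehomogenize with respect to $x_0$, say.

We obtain the $B$-point $(x,y)$ of $P$ and the $B$-points $(x,y^{(i)})$ of $X$, with $y\equiv y^{(i)}\bmod t^{\nu_i}$. In particular $\nu(\cI_X)\ge\nu_1$. The points $(x,y^{(i)})$ are the $d$ sections of a finite flat $B$-scheme, obtained from $f$ by base change. The number of sections through a point of the closed fibre is the length of the fibre at this point. So by Lemma 2.5 and semicontinuity, at most $m$ of the numbers $\nu_i$ are positive.

We claim that $\nu(\cI_R)\ge\nu_2$. Assume that $\nu_2>0$, and let $F=(F_1,\dots,F_e)$ be polynomials which generate $\cI_X$ at the centre of $\nu$. Write $y^{(2)}-y^{(1)}=t^s\xi$, where $\xi\in B^e$ is non-zero modulo $t$ and $s\ge\nu_2$. Both $(x,y^{(1)})$ and $(x,y^{(2)})$ lie on $X$, so Taylor's formula gives
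\[\frac{\partial F}{\partial y}(x,y^{(1)})\,\xi\equiv0\mod t^s .\]
Hence $\det(\partial F/\partial y)$ vanishes modulo $t^s$ at $(x,y^{(1)})$, and thus modulo $t^{\nu_2}$ at $(x,y)$. Together with $F$, this determinant generates $\cI_R$. This proves the claim, and we get
\[\sum_i\nu_i\le\nu(\cI_X)+(m-1)\,\nu(\cI_R).\]

As $X$ is smooth, $F_1,\dots,F_e$ are part of a system of local coordinates on $P$. Pulling back the corresponding volume form, we find $\nu(K_{Y/P})\ge e\,\nu(\cI_X)-1$. Since $\nu(\cI_X)\ge1$ and $u=e(m-1)$, the inequality \eqref{val} follows.

\smallskip
Steps 3, 4 and 5 give morphisms
\[\textstyle\cI_R^u\cI_X\to R\pi_*(\omega(-e\sum E_i))\to R\pi_*(\omega\otimes K)\to\cI_X .\]
Their composition sends a function to the trace of its pull-back, so it is $\deg(\pi)$ times the inclusion. Now we conclude by Step 2.
\end{proof}

We can now prove the main result.

\begin{thm}
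For each $n\ge1$ there is an integer $d_0(n)$ with the following property. If $X\subseteq\PP^r_\C$ is a smooth, irreducible, non-degenerate variety of dimension $n$, codimension at least $2$ and degree $d\ge d_0(n)$, then
\[\reg(X)\le d-1 .\]
\end{thm}

\begin{proof}
For $n=1$ see [11]. Let $n\ge2$. If $r>2n+1$, we project $X$ isomorphically to $X'\subseteq\PP^{2n+1}$. This does not change the cohomology of $\cO_X(k)$, and $H^1(\cI_X(k))$ is a quotient of $H^1(\cI_{X'}(k))$. So $\reg(X)\le\reg(X')$, and we may assume that $r\le2n+1$. Then all constants depend only on $n$.

By Theorem 4.1 there is a number $\epsilon=\epsilon(n)>0$ with the following property. If $\mu\le\epsilon d^2$, and if $\cA$ is a product as in that theorem with at most $1+(n+1)u$ factors, then
\begin{equation}\label{two}
H^i(P,\cA(k))=0\qquad\text{for all } i\ge2\text{ and all }k\ge d/2 .
\end{equation}

\emph{First assume that $\mu>\epsilon d^2$.} If $X$ is a Roth variety, then $b+1>\mu/d>\epsilon d$, so that $c\le2/\epsilon$ for large $d$. So in any case Theorem 4.5 gives
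\[\reg(X)\le(1-\epsilon/2)\,d+O(d^{1-1/r}).\]
For large $d$ this is at most $d-1$.

\emph{Now assume that $\mu\le\epsilon d^2$} and that $d\ge2r+2$. By \eqref{two} we have $H^i(\cI_X(d-1-i))=0$ for $2\le i\le r$. It remains to show that $H^1(\cI_X(d-2))=0$.

Choose very general centres $\Lambda_0,\dots,\Lambda_n$, with ramification divisors $R_0,\dots,R_n$, and put $\cB_\alpha:=\cI_{R_\alpha}^{\otimes u}$. The cone of $\cB_\alpha\to\cO_P$ is supported on $R_\alpha$. As the divisors $R_\alpha$ have no common point, the complex
\[\cC:=\cI_X\otimes\bigotimes_{\alpha=0}^n\operatorname{cone}(\cB_\alpha\to\cO_P)\]
is exact. It has a filtration $\cC_0\subseteq\cC_1\subseteq\dots\subseteq\cC_{n+1}=\cC$ with $\cC_0=\cI_X$ and
\[\cC_j/\cC_{j-1}=\bigoplus_{\alpha_1<\dots<\alpha_j}\cI_X\otimes\cB_{\alpha_1}\otimes\dots\otimes\cB_{\alpha_j}[j].\]
By \eqref{two} we get
\[H^1(\cC_1(d-2))\cong H^0((\cC/\cC_1)(d-2))=0 .\]
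As $\cC_1$ is the cone of $\bigoplus_\alpha\cI_X\otimes\cB_\alpha\to\cI_X$, it follows that the map
\[\bigoplus_{\alpha=0}^nH^1(\cI_X\otimes\cB_\alpha(d-2))\to H^1(\cI_X(d-2))\]
is surjective. But $\cI_X\otimes\cB_\alpha\to\cI_X$ factors through the ideal $\cI_{R_\alpha}^u\cI_X$. So this map is zero by Proposition 5.1, and $H^1(\cI_X(d-2))=0$.
\end{proof}

\begin{cor}
Let $X$ be a smooth irreducible complex projective variety of dimension $n$ and degree $d\ge d_0(n)$. Then $\reg(X)\le d$, with equality if and only if $X$ is a hypersurface in its linear span. In particular, the smooth non-degenerate varieties of dimension $n$ with $\reg(X)>\deg(X)$ form a bounded family.
\end{cor}

\begin{proof}
For the first statement, apply Theorem 5.2 in the linear span of $X$. A non-degenerate variety of degree $d<d_0(n)$ lies in a space of dimension $r\le d+n-1$. So only finitely many pairs $(d,r)$ remain, and for each of them the varieties in question are parametrized by a Chow variety.
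\end{proof}

We also record the result in the language of graded modules. As in [5], let $K^i(\cdot)$ denote the $i$-th deficiency module and $\beg(\cdot)$ the initial degree.

\begin{cor}
Let $X$ be as in Theorem 5.2, with homogeneous coordinate ring $S_X$. Then:
\begin{enumerate}
\item[(a)] $\beg(K^i(S_X))\ge i+2-d$ for all $i$;
\item[(b)] the homogeneous ideal of $X$ is generated in degrees $\le d-1$;
\item[(c)] the Hilbert function of $S_X$ agrees with the Hilbert polynomial in all degrees $\ge d-2$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem 5.2 we have $\reg(S_X)\le d-2$. Now (a) follows by graded local duality, and (b) follows because regularity bounds the generating degree. As $S_X$ has positive depth, all its local cohomology modules vanish in degrees $\geq d-2$, which gives (c) by Serre's formula.
\end{proof}

\end{document}
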